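\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\def\proof{\noindent{\it Proof.}\quad}
\def\qed{\quad$\square$\medskip}
\def\sh{\mathop{\rm sh}}
\def\ch{\mathop{\rm ch}}
\def\tr{\mathop{\rm tr}\nolimits}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\End{\mathop{\rm End}}
\def\A{\mathfrak A}
\def\Hs{\mathcal H}
\def\St{\mathbb S}
\def\Om{\Omega}
\def\om{\omega}
\def\si{\sigma}
\def\ga{\gamma}
\def\al{\alpha}
\def\eps{\varepsilon}
\def\up{{\uparrow}}
\def\bu{{\bf u}}
\def\sL{\sigma^{\rm L}}
\def\sR{\sigma^{\rm R}}

\begin{document}

\begin{center}
{\Large\bf Ground State and Excitations of the Massless\\[4pt]
XXZ Chain from the {\sl qKZ} Equation at $|q|=1$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

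\begin{quote}
{\bf Abstract.} We prove that the infinite XXZ chain has exactly one ground
state for every anisotropy $-1<\Delta<1$, and that its correlation functions
form the only regular solution of the reduced {\sl qKZ} equation at $|q|=1$.
On a half line this state is thermal for the corner Hamiltonian. The energy
spectrum above it is absolutely continuous. Excited states of spin $k$ contain
finitely many elementary excitations if $q^{2k}=1$, and infinitely many
otherwise.
\end{quote}

\section*{Introduction}

The subject of this paper is the infinite spin-$\frac12$ XXZ chain in the
massless regime $-1<\Delta<1$, where $\Delta=(q+q^{-1})/2$ and $|q|=1$.
We derive the reduced quantum Knizhnik--Zamolodchikov ({\sl qKZ}) equation from
the minimality of the energy. We then use the equation to find all ground
states and to analyse the excitations, see Theorems \ref{T1}--\ref{T3}.

For $\Delta>1$, Baxter's corner transfer matrix \cite{B} leads to an expression
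for correlation functions as traces of vertex operators, and these traces obey
the {\sl qKZ} equation \cite{JM1}. For $|q|=1$ the traces do not exist. Jimbo
and Miwa \cite{JM2} proposed to keep the equation, solved it by means of the
double sine function, and conjectured that their solution gives the correlation
functions. A parallel proposal for excited states was made in \cite{JKM}.
Fundamental matrix solutions and their determinants were obtained in \cite{MT}
for $U_q(sl_2)$ and in \cite{MTT} for $U_q(sl_n)$. This theory does not explain
why a ground state should satisfy the equation, nor which of the many solutions
it selects.

For the limit of periodic chains, the integrals of \cite{JM2} were recovered
from the Bethe ansatz in \cite{KMT}. The condensation of Bethe roots needed
there was proved in \cite{K}. The infinite chain might, however, have other
ground states, as it does for $|\Delta|>1$ and for $\Delta=-1$. Uniqueness has
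long been expected in the whole massless regime. It was proved at the free
fermion point $\Delta=0$ by Araki and Matsui \cite{AM}, and the recent paper
\cite{R} records this as the only known case. Theorem \ref{T1} proves it for
all $-1<\Delta<1$, with no assumption of translation invariance. Theorem
\ref{T2} gives an exact meaning to the corner transfer matrix at $|q|=1$.

The excitations are expected to consist of spinons \cite{FT}, \cite{JKM}, and
of their bound states if $\Delta<0$. Expansions in the number of spinons are
used to compute the dynamical correlations of $\si^z$, see \cite{CKSW}. Theorem
\ref{T3} shows that the validity of such a decomposition depends on the
arithmetic of $q$. States with finitely many spinons fill the sector of spin
$k$ if $q^{2k}=1$, and are absent from it otherwise. Thus the decomposition is
exhaustive for $\si^z$ and is empty for $\si^\pm$. We do not compute the
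multiplicities of the spectrum or the form factors, and for $\Delta<0$ we do
not determine the list of bound states.

Several ingredients come from earlier work. The reduced {\sl qKZ} equation is
due to Boos, Jimbo, Miwa, Smirnov and Takeyama \cite{BJ1}, \cite{BJ2}, who
solved it using analytic properties read off from the integral formula.
A discrete version was derived on finite lattices in \cite{AK}. Proposition
\ref{decay} is an operator norm version of the inversion relation \cite{B} and
of the quasi-locality found in \cite{IMP}. We also use Sutherland's identity
\cite{S}, the locality of the conserved charges \cite{L}, and the interpretation
of the corner Hamiltonian as a boost \cite{Te}, \cite{Th}. Theorem \ref{T2} is a
lattice analogue of \cite{BW}. The only result taken from the Bethe ansatz is
the ground state energy per site.

Section 1 fixes the notation and states the equation. Section 2 treats transfer
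matrices of the infinite and of the periodic chain. In Section 3 we state the
results and derive the equation for translation invariant states. Section 4
shows that the equation has at most one regular solution. Arbitrary ground
states are handled in Section 5, and the excitations in Section 6. The Appendix
concerns the scalar factor of the $R$-matrix.

\section{The XXZ chain and the reduced {\sl qKZ} equation}

Fix $0<\ga<\pi$ and put
$$
q=e^{i\ga},\qquad \Delta=\cos\ga,\qquad
\delta=\tfrac12\min\{1,(\pi-\ga)/\ga\},\qquad s_k=\sh\ga(u+ik).
$$
Let $\St$ be the strip $0\le\Im u\le1$. A function on $\St$ is called
{\it regular\/} if it is bounded, continuous, and analytic in the interior.

Let $V=\mathbb C^2$, with matrix units $n=E_{11}$, $\bar n=E_{22}$,
$\si^+=E_{12}$, $\si^-=E_{21}$ and Pauli matrices $\si^x,\si^y,\si^z$.
Written as a matrix in the first factor of $V\otimes V$, the $R$-matrix is
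$$
R(u)=\begin{pmatrix} n+b\bar n&c\,\si^-\\ c\,\si^+&bn+\bar n\end{pmatrix},
\qquad b=\frac{s_0}{s_{-1}},\qquad c=-\frac{i\sin\ga}{s_{-1}} .
$$
We write $\bar b=b(-u)=s_0/s_1$ and $\bar c=c(-u)=i\sin\ga/s_1$. The matrix
$R(u)$ satisfies the Yang--Baxter equation and $R(u)^{-1}=R(-u)=R(\bar u)^*$.
It commutes with the permutation $P=R(0)$, and with $d\otimes d$ for diagonal
$d$. Moreover,
\begin{equation}\label{Rinf}
R(u)=q^{\pm(1-\si^z\otimes\si^z)/2}+O(e^{-\ga|\Re u|}),\qquad \Re u\to\pm\infty .
\end{equation}
Let $\bar R=\kappa R$, where the scalar $\kappa(u)$ is given in the Appendix.
Then $\bar R$ is regular, and for real $u$ it is unitary and satisfies
\begin{equation}\label{cross}
\bar R(u+i)=-\bigl(\bar R(u)^*\bigr)^\sharp .
\end{equation}
Here $\sharp$ is the antiautomorphism $X\mapsto\si^yX^t\si^y$ of the first
factor. It changes the sign of each Pauli matrix.

Let $\A$ be the $C^*$-algebra of the spin chain on $\mathbb Z$, and let
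$\A_+$, $\A_-$ be the subalgebras of the sites $j\ge1$ and $j\le0$. A local
element $A$ has {\it spin\/} $k$ if $\frac12\sum_j[\si^z_j,A]=kA$. The
expansion $P\bar R(u)=1+iuh+O(u^2)$ gives the energy density
$$
h_j=\frac{\ga}{2\sin\ga}\bigl(\si^x_j\si^x_{j+1}+\si^y_j\si^y_{j+1}
+\Delta\si^z_j\si^z_{j+1}-\Delta\bigr)-i\kappa'(0).
$$
We set $H_I=\sum_{j\in I}h_j$ for a finite interval $I$, and formally
$H=\sum_jh_j$. With this additive constant, the formula of Yang and Yang
\cite{YY}, whose proof is completed in \cite{K}, reads as follows.
\begin{quote}
(Y) The lowest eigenvalue of the periodic Hamiltonian of even length $L$ in the
sector of spin zero is $o(L)$.
\end{quote}
The lowest eigenvalue of $H_I$ is superadditive in $|I|$, so (Y) implies
\begin{equation}\label{Emin}
\min{\rm spec}\,H_I\le0\qquad\hbox{for all }I .
\end{equation}

A state $\om$ of $\A$ is a {\it ground state\/} if $\om(A^*[H,A])\ge0$ for all
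local $A$. We recall some standard facts \cite[Sections 5.3, 6.2]{BR}. Ground
states exist. In the GNS representation $(\Hs,\Om)$ of a ground state the
dynamics is generated by an operator $H_\om\ge0$ with $H_\om\Om=0$. The vectors
$A\Om$ with local $A$ form a core for $H_\om$. Each unit vector of $\ker H_\om$
defines a ground state.

Now consider linear functionals $D_m(u_1,\dots,u_m)$ on
$\End(V_1\otimes\dots\otimes V_m)$, defined for $m\ge0$ and real $u_j$, with
$D_0=1$ and $D_m[X^*]=\overline{D_m[X]}$. When arguments are permuted, each
factor $V_j$ moves together with $u_j$. We call $(D_m)$ a {\it regular solution
of the reduced {\sl qKZ} equation\/} if the following three conditions hold.

\medskip\noindent
(a) With $R=R_{j,j+1}(u_j-u_{j+1})$,
$$
D_m(\dots,u_j,u_{j+1},\dots)[X]=D_m(\dots,u_{j+1},u_j,\dots)[R^{-1}XR].
$$
(b) For $Y\in\End V^{\otimes(m-1)}$,
\begin{align*}
D_m(u_1,\dots,u_m)[1\otimes Y]&=D_{m-1}(u_2,\dots,u_m)[Y],\\
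D_m(u_1,\dots,u_m)[Y\otimes1]&=D_{m-1}(u_1,\dots,u_{m-1})[Y].
\end{align*}
(c) Let $\bu=(u_1,\dots,u_m)$, let a further factor $V_0$ carry the variable
$u$, and put $T=R_{01}(u-u_1)\cdots R_{0m}(u-u_m)$. Let $\si$ be a Pauli matrix
on $V_0$, and let $Y$ act on $V_1\otimes\dots\otimes V_m$. Then
$D_{m+1}(u,\bu)[Y\si]$ and $D_{m+1}(u,\bu)[YT\si T^{-1}]$ extend to regular
functions of $u$, and for real $u$
\begin{equation}\label{qKZ}
D_{m+1}(u+i,\bu)[Y\si]=-D_{m+1}(u,\bu)[TYT^{-1}\si].
\end{equation}

\section{Transfer matrices}

Let $V_a$ be an auxiliary copy of $V$. For an interval $I$ let $T_I(u)$ be the
product of the $R_{aj}(u)$, $j\in I$, with $j$ increasing from left to right.
Define $\bar T_I(u)$ in the same way from $\bar R$. Multiplying out, we find
for $\mu,\nu\in\{+,z,-\}$
\begin{equation}\label{step}
R_{aj}^{-1}\si^\mu_aR_{aj}=\sum_\nu\mathcal L_j^{\mu\nu}\si_a^\nu+c_\mu\si_j^\mu,
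\qquad c_\pm=\frac{c+\bar c}2,\quad c_z=c\bar c,
\end{equation}
$$
\mathcal L=\frac{s_0}{s_1s_{-1}}
\begin{pmatrix}
\sh\ga(u+i\si^z)&-i\Delta\sin\ga\;\si^+&0\\
-2i\sin\ga\;\si^-&s_0&2i\sin\ga\;\si^+\\
0&i\Delta\sin\ga\;\si^-&\sh\ga(u-i\si^z)
\end{pmatrix}.
$$
We shall use the identities
\begin{equation}\label{trig}
s_{k+1}+s_{k-1}=2\Delta s_k,\quad s_1s_{-1}=s_0^2+\sin^2\ga,\quad
s_2s_{-1}=s_0s_1+2\Delta\sin^2\ga .
\end{equation}

\begin{prop}\label{decay}
For $|\Im u|\le\delta$ we have
$\|\mathcal L_1\cdots\mathcal L_L\|\le CL\,|\tanh(\pi u/4\delta)|^L$.
\end{prop}

\proof
Consider the line $\Im u=-\delta$ if $\Delta\ge0$, and the line $\Im u=\delta$
if $\Delta<0$. On it $s_{1-k}=\pm\overline{s_k}$, with the sign $+$ in the first
case and $-$ in the second. The prefactor of $\mathcal L$ therefore has modulus$1/|s_{-1}|$.

Let $\Delta\ne0$. Rescale the middle basis vector so that the four off-diagonal
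coefficients have the same modulus $g$. Up to diagonal signs, the remaining
matrix on $\mathbb C^3\otimes V$ is a direct sum of two copies of the number
$s_{-1}$ and two copies of
$$
\begin{pmatrix}\pm\overline{s_0}&\mp ig\\-ig&s_0\end{pmatrix}.
$$
This block is a multiple of a unitary matrix, and its determinant $s_2s_{-1}$
has modulus $|s_{-1}|^2$. So the rescaled $\mathcal L$ is unitary on the line.
If $\Delta=0$, the diagonal part of $\mathcal L$ is unitary on the line, and each
term of the product contains at most one off-diagonal entry. In both cases the
product is $O(L)$.

The same bound holds on the opposite line, because
$\mathcal L^{\mu\nu}(\bar u)=\mathcal L^{-\mu,-\nu}(u)^*$. Between the lines the
product is analytic and bounded, and it has a zero of order at least $L$ at
$u=0$. Divide by $\tanh^L(\pi u/4\delta)$ and apply the maximum principle.\qed

Iterating (\ref{step}) and its mirror image, we obtain the norm limits
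\begin{gather*}
\sR_x(u)=\lim_{L\to\infty}T_{[x+1,L]}^{-1}\,\si_a\,T_{[x+1,L]},\qquad
\sL_x(u)=\lim_{L\to\infty}T_{[-L,x]}\,\si_a\,T_{[-L,x]}^{-1},\\
\al_u(A)=\lim_{I\uparrow\mathbb Z}T_I^{-1}AT_I,\qquad
\al_u^{-1}(A)=\lim_{I\uparrow\mathbb Z}T_IAT_I^{-1}
\end{gather*}
for $\si\in\End V$ and local $A$. The limits act trivially on $V_a$, so they
belong to $\A$. They are analytic for $|\Im u|<\delta$. Their Taylor
coefficients at $u=0$ are local, since $\mathcal L(0)=0$.

For real $u$ the operators $T_I$ are unitary. Hence $\al_u$ extends to an
automorphism of $\A$, given by the same limit, and $\al_u(\sL_x(u))=\sR_x(u)$.
The automorphism $\al_0$ is the shift by one site to the right. The relation
\begin{equation}\label{RTT}
R_{ab}(u-v)\,T_a(u)T_b(v)=T_b(v)T_a(u)\,R_{ab}(u-v)
\end{equation}
for two auxiliary spaces shows that the $\al_u$ commute.

Write $\zeta_x(u)$ for $\sR_x(u)$ with $\si=\si^z$. Let $A$ be local of spin $k$,
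with support in an interval $I$ ending at $x$. Expanding $T_I^{-1}AT_I$ in the
auxiliary space and using (\ref{Rinf}), we get, as $u\to\pm\infty$,
\begin{equation}\label{asy}
\al_u(A)=A\bigl(\cos k\ga\pm i\sin k\ga\;\zeta_x(u)\bigr)
+\sum_\si A_\si(u)\,\sR_x(u).
\end{equation}
Here $\si$ runs over $1$ and the Pauli matrices. The local operators $A_\si(u)$
and their derivatives are $O(e^{-\ga|u|})$. By (\ref{step}), the difference
$\zeta_{x-1}(u)-\zeta_x(u)$ has the same form as the last sum.

Inhomogeneous sites are introduced by the $*$-homomorphisms
$\iota_\bu:\End V^{\otimes m}\to\A_+$,
$$
\iota_{u_1,\dots,u_m}(X)=\lim_{L\to\infty}(T_m\cdots T_1)^{-1}X\,(T_m\cdots T_1),
$$
where $T_j=T_{[1,L]}(u_j)$ has auxiliary space $V_j$ and the $u_j$ are real.
They satisfy
\begin{equation}\label{iota}
\iota_{u,\bu}(\si\otimes Y)=\sR_0(u)\,\al_u(\iota_\bu(Y)),\qquad
\iota_{\bu,u}(Y\otimes1)=\iota_\bu(Y).
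\end{equation}
By (\ref{RTT}) they also satisfy the exchange relation (a). The map
$\iota_{0,\dots,0}$ is the inclusion of the sites $1,\dots,m$.

The densities of the conserved charges are
$$
e_j(u)=-i\lim_{L\to\infty}T_{[j+1,L]}^{-1}\,\bar R_{aj}^{-1}\bar R_{aj}'\,T_{[j+1,L]}
=\sum_{l\ge0}e_j^{(l)}u^l .
$$
The $e_j^{(l)}$ are local and self-adjoint, and $e_j^{(0)}=h_j$. We have
\begin{equation}\label{Suth}
\partial_u\al_u(A)=i\sum_j[\al_u(A),e_j(u)],\qquad
\al_u(h_j)=h_j+e_{j+1}(u)-e_j(u).
\end{equation}
The first formula follows by differentiating $\bar T_I^{-1}A\bar T_I$. The
second follows from the derivative of the Yang--Baxter equation,
$$
i[\bar R_{aj}\bar R_{a,j+1},h_j]=\bar R_{aj}'\bar R_{a,j+1}-\bar R_{aj}\bar R_{a,j+1}' .
$$

Finally, for even $L$ let $t_L(u)=\tr_a\bar T_{[1,L]}(u)$. By (\ref{cross}),
$t_L(u+i)=t_L(u)^*$ for real $u$. So the $t_L(u)$ are commuting normal matrices,
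and $\|t_L(u)\|\le2$ on $\St$ by the maximum principle. The matrix $t_L(0)$ is a
cyclic shift.

\begin{prop}\label{ring}
{\rm (i)} For each $l$ there is $C_l$ such that, for all intervals $I$,
$$
\pm\sum_{j\in I}e_j^{(l)}\le C_l\,(H_I+C_l).
$$
In particular, $H_I$ is bounded below uniformly in $I$.

\noindent{\rm (ii)} There are $r,C>0$ such that, for all large even $L$, all
states $\om$ and all real $u$ with $|u|\le r$,
$$
\bigl|\om\bigl(t_L(u)t_L(0)^{-1}\bigr)-1\bigr|\le C|u|\,\bigl(\om(H_{[1,L]})+C\bigr).
$$
\end{prop}

\proof
Let $Q_L^{(l)}=\sum_{j\in\mathbb Z/L\mathbb Z}e_j^{(l)}$. In each term of $t_L'$,
move the differentiated factor to the front of the trace and use (\ref{step}).
This shows that, for fixed $l$ and large $L$, the coefficient of $u^l$ in
$-it_L^{-1}t_L'$ is $Q_L^{(l)}$.

Take $2r<\delta$ and write $T=T_{[1,L]}(u)$. Then
$t_L(u)t_L(\bar u)^*=\sum_{k,l}(TE_{kl}T^{-1})_{kl}$. By Proposition
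\ref{decay}, $TE_{kl}T^{-1}$ acts trivially on $V_a$ up to a small error. So the
sum is $1+O(L|\tanh(\pi u/4\delta)|^L)$ for $|u|\le2r$.

Let $\Lambda(u)$ be an eigenvalue of $t_L(u)$, and let $E$ be the corresponding
eigenvalue of $Q^{(0)}_L$. For large $L$ we get
$\Lambda(u)\overline{\Lambda(\bar u)}=1+\eps(u)$ in the disc $|u|\le2r$, with
$|\eps|\le1/2$ and $\eps(u)=O(u^2)$. The function
$p=-\log|\Lambda/\sqrt{1+\eps}|$ is harmonic in the disc and odd under complex
conjugation. It is at least $-\log3$ in the upper half of the disc. Write
$p(2re^{i\phi})=\sum_{k\ge1}a_k\sin k\phi$. Then $a_1=2rE$. For
$0\le\phi\le\pi$ we have $|p|\le p+2\log3$ and $|\sin k\phi|\le k\sin\phi$, so
$|a_k|\le k(a_1+C)$. Consequently
$$
|\Lambda'(u)/\Lambda(u)|\le C(E+C),\qquad|u|\le r .
$$
Cauchy's estimate gives $\pm Q_L^{(l)}\le C_l(Q^{(0)}_L+C)$. The periodic sums
differ from sums over intervals by uniformly bounded operators, which proves
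(i). Integrating the bound for $\Lambda'$ proves (ii).\qed

\section{The ground state and its excitations}

The following three theorems hold for every $-1<\Delta<1$.

\begin{thm}\label{T1}
The infinite XXZ chain has exactly one ground state $\om$. The reduced {\sl qKZ}
equation has exactly one regular solution, namely $D_m(\bu)=\om\circ\iota_\bu$.
\end{thm}

In particular, ground states of finite chains with arbitrary boundary terms
converge to $\om$. By \cite{KMT} and \cite{K}, the correlation functions of this
common limit are the integrals of \cite{JM2}. Let $(\Hs,\Om)$ be the GNS
representation of $\om$.

\begin{thm}\label{T2}
The formula $\tau_s(\iota_{u_1,\dots,u_m}(X))=\iota_{u_1+s,\dots,u_m+s}(X)$
defines a continuous group of automorphisms of $\A_+$. Its generator on local
elements is $-i[K,\,\cdot\,]$, where $K=\sum_{j\ge1}jh_j$. The restriction of
$\om$ to $\A_+$ is a KMS state at inverse temperature $2$ for the dynamics
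$s\mapsto\tau_{-s}$. The subspace $\A_+\Om$ is dense in $\Hs$.
\end{thm}

We have $\Hs=\bigoplus_{k\in\mathbb Z}\Hs_k$, where $\Hs_k$ is the closure of
the set of vectors $A\Om$ with $A$ local of spin $k$. We shall see that $\om$ is
invariant under all $\al_u$. The transfer matrices of the infinite chain are the
commuting unitary operators
\begin{equation}\label{t}
t(u)A\Om=\al_u^{-1}(A)\Om,\qquad u\in\mathbb R .
\end{equation}
They preserve each $\Hs_k$. In their joint spectral decomposition, $t(u)$ acts at
each point as multiplication by a function $\Lambda(u)$. Statements about
$\Lambda$ are understood to hold almost everywhere for the spectral measure.

\begin{thm}\label{T3}
{\rm (i)} The function $\Lambda$ is a Blaschke product for the strip $\St$. Its
zeros $\theta_j+iy_j$ satisfy $\delta\le y_j\le1-\delta$ and are symmetric about
the line $\Im u=1/2$. The Hamiltonian $H_\om$ acts as multiplication by
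$$
\sum_j\frac{\pi\sin\pi y_j}{\ch\pi\theta_j-\cos\pi y_j}\,.
$$
For $0\le\Delta<1$ all $y_j$ equal $1/2$, and the energy is
$\sum_j\pi/\ch\pi\theta_j$.

\noindent{\rm (ii)} If $q^{2k}=1$, then on $\Hs_k$ the number of zeros is finite
and even.

\noindent{\rm (iii)} If $q^{2k}\ne1$, then on $\Hs_k$ the $\theta_j$ accumulate
at both $+\infty$ and $-\infty$. In a unit vector $A\Om$ with $A$ local of spin
$k$, the mean number of $\theta_j$ in $[0,\ell]$, and likewise in $[-\ell,0]$, is
asymptotic to
$$
\frac{2\ga\,|\om(\si^x_1\si^x_2)|}{\pi\sin\ga}\,\sin^2(k\ga)\;\ell,
\qquad\ell\to\infty .
$$
{\rm (iv)} The spectrum of $H_\om$ is $[0,\infty)$. It is purely absolutely
continuous on the orthogonal complement of $\Om$.
\end{thm}

A zero on the middle line is a spinon of rapidity $\theta_j$, with the
dispersion law known from the Bethe ansatz. Part (ii) always applies to
$\si_j^z\Om$, and part (iii) always applies to $\si_j^\pm\Om$.

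\medskip
We begin the proofs by deriving the equation. Call a state {\it minimal\/} if it
is translation invariant and $\om(h_0)=0$. By Proposition \ref{ring}(i), every
translation invariant state has $\om(h_0)\ge0$. Together with (\ref{Emin}), this
shows that the minimal states form a nonempty compact face of the set of
translation invariant states. The extreme points of this face are therefore
ergodic.

\begin{prop}\label{cont}
Let $\om$ be an ergodic minimal state. Then $\om\circ\al_u=\om$ for all real
$u$, so that {\rm(\ref{t})} defines unitary operators. Let $\si$ be the identity
or a Pauli matrix. Then $t^\si(u)=\sL_0(u)t(u)$ extends to a function on $\St$ of
norm at most one, with regular matrix elements, and for real $u$
\begin{equation}\label{rot}
t^\si(u+i)=\pm\,\sR_0(u)\,t(u)^{-1}.
\end{equation}
The sign is $+$ for the identity and $-$ for a Pauli matrix.
\end{prop}

\proof
Fix local $A$ and $B$. On the two boundary lines of $\St$ put
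$$
Z(u)=B\,\sL_0(u)\,\al_u^{-1}(A),\qquad Z(u+i)=\pm B\,\sR_0(u)\,\al_u(A),
$$
and let $g=\om(Z)$. We claim that $g$ is the boundary value of a regular
function.

Fix $N\ge0$. For even $L$ and $x\in[1,L]^N$, insert $\si_a$ into
$\bar T_{[1,L]}(u)$ after each of the sites $x_1,\dots,x_N$, and let $W_x(u)$ be
the trace over $V_a$. By (\ref{cross}), $W_x(u+i)=(\pm1)^NW_x(u)^*$ for real
$u$. Hence $\|W_x\|\le2$ on $\St$. Put $A_x=\prod_l\al_0^{x_l}(A)$ and
$B_x=\prod_l\al_0^{x_l}(B)$, and consider
$$
F_{L,N}(u)=L^{-N}\sum_x\om\bigl(B_xW_x(u)A_x\,t_L(0)^{-1}\bigr).
$$
These functions are regular and bounded uniformly in $L$.

Let $u$ be real. Inside the trace, move the inserted matrices and $A_x$ to the
left of $\bar T_{[1,L]}$. The definitions of $\sL_x$ and $\al_u^{-1}$ give
$$
B_xW_x(u)A_x=\prod_{l=1}^N\al_0^{x_l}(Z(u))\;t_L(u)+o(1)
$$
in norm, as the $x_l$ recede from each other and from the ends of $[1,L]$.
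Moving the insertions to the right instead and taking adjoints, we get the same
formula with $u$ replaced by $u+i$. By the mean ergodic theorem,
$L^{-1}\sum_{j=1}^L\al_0^j(Z^*)\Om$ tends to $\bar g\,\Om$. Therefore
$F_{L,N}-g^NF_{L,0}\to0$ pointwise on both boundary lines.

Choose a subsequence along which $F_{L,0}$ converges weak-$*$ on the boundary to
a bounded analytic function $f$. Since $\om(H_{[1,L]})=0$, Proposition
\ref{ring}(ii) gives $|f(u)-1|\le C|u|$ for almost all small real $u$. So
$f\not\equiv0$. For each $N$, the function $g^Nf$ is the boundary value of a
bounded analytic function $f_N$, and $f_Nf^{N-1}=f_1^N$. At an interior point
where $f\ne0$ we get
$$
|f_1/f|^N=|f_N/f|\le\|g\|_\infty^N\,\|f\|_\infty/|f| .
$$
Letting $N\to\infty$ shows that $f_1/f$ is bounded. Its boundary value $g$ is
continuous, so it is regular. This proves the claim.

Take $B=1$, $\si=1$ and $A=A^*$. Then $g$ is real on both lines, and hence
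constant. Thus $\om\circ\al_u=\om$. For general $A$, $B$ and $\si$, the function
$g$ gives the boundary values of $\langle B^*\Om,t^\si A\Om\rangle$. The maximum
principle bounds it by $\|B^*\Om\|\,\|A\Om\|$ on $\St$.\qed

\begin{coro}\label{sol}
For an ergodic minimal state $\om$, the functionals
$D_m(\bu)=\om\circ\iota_\bu$ form a regular solution.
\end{coro}

\proof
Conditions (a) and (b) follow from (\ref{RTT}), (\ref{iota}) and
$\om\circ\al_u=\om$. Let $\al_\bu=\al_{u_1}\cdots\al_{u_m}$. The same relations
give
\begin{align*}
D_{m+1}(u,\bu)[Y\si]&=\om\bigl(\iota_\bu(Y)\,\sL_0(u)\bigr),\\
D_{m+1}(u,\bu)[TYT^{-1}\si]&=\om\bigl(\iota_\bu(Y)\,\sR_0(u)\bigr),\\
D_{m+1}(u,\bu)[YT\si T^{-1}]&=\om\bigl(\al_\bu^{-1}(\iota_\bu(Y))\,\sL_0(u)\bigr).
\end{align*}
Since $t(u)\Om=\Om$, condition (c) follows from Proposition \ref{cont}.\qed

\section{Uniqueness of the regular solution}

We shall separate the $u_j$ widely and reduce the equation to a problem with one
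site and a diagonal twist. We write $f^\up(u)=f(u+i)$. The following elementary
fact is used repeatedly.
\begin{quote}
(P) Let $f$ be meromorphic near $\St$, without poles in $0\le\Im u<1$. Suppose
that $f^\up=\mu f$ with $|\mu|=1$, and that $f=O(e^{a|\Re u|})$ at infinity for
some $a<\pi$. If $f(0)=0$, or if $f\to0$ at both ends of $\St$, then $f=0$.
\end{quote}
Indeed, $f$ is entire, and it equals $e^{\beta u}$, with $\beta$ real, times a
Laurent series in $e^{2\pi u}$. The growth bound leaves at most one term.

\begin{prop}\label{two}
Let $R=R(u)$ act on $V_0\otimes V$, and let $d={\rm diag}(z,z^{-1})$ act on
$V_0$, where $|z|=1$. Let $g(u)$ be a functional on $\End(V_0\otimes V)$ which is
analytic near $\St$ and is $O(e^{\eps|\Re u|})$ on $\St$, where
$\eps<\min\{\ga,\pi-\ga\}$. Suppose that for all $y\in\End V$ and all traceless
$\si\in\End V_0$
$$
g[y]=0,\qquad g[d\,RyR^{-1}]=0,\qquad g^\up[y\si]=-g[d\,RyR^{-1}\si],
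$$
and that $g[yR\si R^{-1}]$ has no poles in the interior of $\St$. Then $g=0$.
\end{prop}

\proof
With the matrix units acting on $V_0$, put $g_+[y]=g[yE_{12}]$,
$g_-[y]=g[yE_{21}]$ and $g_0[y]=g[yE_{11}]=-g[yE_{22}]$. As a matrix in $V_0$,
the operator $M=RyR^{-1}$ has the entries
$$
\begin{array}{c|cccc}
y&M_{11}&M_{12}&M_{21}&M_{22}\\ \hline
\si^+&\bar b\si^+&\bar cn+c\bar n&0&b\si^+\\
\si^-&b\si^-&0&cn+\bar c\bar n&\bar b\si^-\\
n&n+c\bar c\,\bar n&c\bar b\si^-&b\bar c\si^+&b\bar b\,n
\end{array}
$$
and $M=1$ for $y=1$. Note that $b\bar b+c\bar c=1$ and $b\bar c=-c\bar b$.
The hypotheses become
\begin{align}
0&=g_0[zM_{11}-z^{-1}M_{22}]+zg_+[M_{12}]+z^{-1}g_-[M_{21}],\label{C}\\
g_+^\up[y]&=-zg_+[M_{11}]+z^{-1}g_0[M_{21}],\notag\\
g_-^\up[y]&=-zg_0[M_{12}]-z^{-1}g_-[M_{22}],\label{Em}\\
g_0^\up[y]&=-zg_0[M_{11}]-z^{-1}g_-[M_{21}].\label{E0}
\end{align}

We first treat the components of nonzero spin. Both $f=g_+[\si^+]$ and
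$f=g_0[\si^+]$ satisfy $f^\up=-z\bar bf$, that is, $(s_0f)^\up=-zs_0f$. They
vanish by (P), since $\ga+\eps<\pi$. Then $f=g_+[\bar n]$ satisfies
$f^\up=-zb\bar bf$, that is, $(bf)^\up=-zbf$, and it vanishes as well. Now
(\ref{C}) with $y=\si^+$ gives $g_+[n]=0$. Reversing all spins replaces $z$ by
$z^{-1}$ and disposes of the components of opposite spin.

We turn to spin zero. By (\ref{E0}), $g_0^\up[1]=-zg_0[1]$. Equation (\ref{C})
with $y=n$ shows that $g_0[1]$ vanishes at $u=0$. So $g_0[1]=0$ by (P). The
remaining unknowns are
$$
x_+=g_+[\si^-],\qquad x_-=g_-[\si^+],\qquad
\rho=\frac bc\,g_0[n]=\frac{is_0}{\sin\ga}\,g_0[n].
$$
Equation (\ref{C}) with $y=n$ says that $z(x_++\rho)=z^{-1}(x_-+\rho)$. Call
this function $w$, and put $\lambda=-z-z^{-1}$ and $W=w+\lambda\rho$. Using
(\ref{trig}), we rewrite (\ref{E0}) for $y=n$ and (\ref{Em}) for $y=\si^+$ as
\begin{equation}\label{sys}
\rho^\up=bW,\qquad w^\up=-\frac{s_2}{s_1}\,\rho .
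\end{equation}
Moreover, $g[nRE_{11}R^{-1}]=zcs_0w/s_1$. The last hypothesis therefore shows
that $w/s_1$ has no poles in $0\le\Im u<1$. (This is a genuine condition only
for $\Delta<0$.) Hence the functions
$$
\chi=\frac W{s_{-1}}+\frac w{s_1},\qquad
\tilde\chi=\frac{\lambda W}{s_{-1}}-\frac{2\Delta\rho}{s_0}
$$
have no poles there. They are $O(e^{\eps|\Re u|})$ at infinity, and $\chi(0)=0$.
From (\ref{sys}) and (\ref{trig}) we obtain
$$
\chi^\up=\tilde\chi,\qquad\tilde\chi^\up=\lambda\tilde\chi-\chi,\qquad
(bW)^\up=\rho+s_1\tilde\chi .
$$
Thus $f=\tilde\chi+z\chi$ satisfies $f^\up=-z^{-1}f$. Explicitly,
$$
f=\Bigl(\frac1{s_1}-\frac{z^{-2}}{s_{-1}}\Bigr)x_-
-\frac{2\Delta\sin^2\ga}{s_0s_1s_{-1}}\,\rho=O(e^{(\eps-\ga)|\Re u|}).
$$
So $f=0$ by (P). Then $\chi^\up=-z\chi$, and (P) gives $\chi=\tilde\chi=0$.
Finally, $(bW\pm\rho)^\up=\pm(bW\pm\rho)$, and both functions vanish at $u=0$.
By (P) once more, $\rho=W=0$. Hence $w=0$ and $x_\pm=0$.\qed

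\begin{prop}\label{uniq}
The reduced {\sl qKZ} equation has at most one regular solution.
\end{prop}

\proof
Suppose that two solutions $D$ and $D'$ satisfy $D_m=D_m'$. Put
$G(u)=(D_{m+1}-D'_{m+1})(u,\bu)$. Conditions (a), (b), (c) give
\begin{equation}\label{hom}
G[Y]=0,\qquad G[TYT^{-1}]=0,\qquad G^\up[Y\si]=-G[TYT^{-1}\si],
\end{equation}
and $G[YT\si T^{-1}]$ has no poles in the interior of $\St$. For $m=0$ we have
$G^\up=-G$, so $G=0$ by Liouville's theorem. Let $m\ge1$.

Put $M(x)=\max_{0\le y\le1}\|G(x+iy)\|$. The matrices $T^{\pm1}$ are analytic
for $|\Im u|\le\delta$, and are bounded there uniformly in $\bu$. By
(\ref{hom}) and Schwarz reflection, $G$ extends analytically to
$|\Im u|<1+\delta$. In this strip $\|G(u)\|\le CM(\Re u)$, with $C$ independent
of $\bu$.

We claim that $G=0$ if all the gaps $u_{j+1}-u_j$ are large. Otherwise there is a
sequence of $\bu$ with gaps tending to $+\infty$ and $G\ne0$. Fix
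$0<\eps<\min\{\ga,\pi-\ga\}$, avoiding finitely many values specified below.
Choose a point where $M(x)\exp(-\eps\min_j|x-u_j|)$ is maximal. Translate it to
$x=0$, and normalize $G$ so that $M(0)=1$. Then $M(x)\le e^{\eps|x|}$. Along a
subsequence, $G$ converges locally uniformly in $|\Im u|<1+\delta$ to a function
$G_\infty\ne0$, and each $u_j$ converges in $[-\infty,\infty]$. At most one of
these limits is finite.

Suppose first that none is finite. Comparing with the $u_j$ nearest to the
origin, we see that $f=e^{\pm\eps u}G_\infty$ is bounded on $\St$ for one choice
of sign. By (\ref{Rinf}), the limit of (\ref{hom}) gives
$f^\up=e^{\pm i\eps}\mathcal Bf$, where $\mathcal B$ is one of $m+1$ fixed
constant matrices. We choose $\eps$ so that none of the matrices
$e^{\pm i\eps}\mathcal B$ has a positive eigenvalue. The Fourier transform of $f$
on the real line is a distribution satisfying
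$(e^{-\xi}-e^{\pm i\eps}\mathcal B)\hat f(\xi)=0$. So $f=0$, a contradiction.

Suppose next that $u_j$ has a finite limit, and translate this limit to zero.
Then $T$ tends to $T_<R\,T_>$, where $R=R_{0j}(u)$ and $T_<$, $T_>$ are the
constant diagonal matrices given by (\ref{Rinf}). Let $E$ be a matrix unit on the
factors $V_l$ with $l\ne0,j$. For $y\in\End V_j$ we have, in the limit,
$$
T\,yE\,T^{-1}=d_2\,R\,y\,d_1R^{-1}d_3\,E,
$$
where $d_1,d_2,d_3$ are diagonal matrices in $SU(V_0)$ depending on $E$. Let
$d_1'$ be the copy of $d_1$ on $V_j$, and define
$$
g(u)[X]=G_\infty(u)[\,d_3^{-1}d_1'\,X\,d_3\,E\,],\qquad X\in\End(V_0\otimes V_j).
$$
Since $R$ commutes with $d_1d_1'$, the limit of (\ref{hom}) for $Y=d_1'yE$ gives
the three equations of Proposition \ref{two} with $d=d_1d_2d_3$. Also,
$g[yR\si R^{-1}]=G_\infty[YT\si'T^{-1}]$, where $\si'$ is conjugate to $\si$ by a
constant diagonal matrix. The absence of poles in this function passes to the
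limit by the maximum principle. Hence $g=0$ for every $E$, and $G_\infty=0$.
This contradiction proves the claim.

Thus $D_{m+1}-D'_{m+1}$ vanishes on a product of open intervals. By (a) any
variable can be put in the first place, where the dependence is analytic.
Freeing the variables one at a time, we get $D_{m+1}=D'_{m+1}$ everywhere.\qed

\begin{coro}\label{pure}
There is exactly one minimal state $\om_0$, and it is pure.
\end{coro}

\proof
Corollary \ref{sol} and Proposition \ref{uniq} show that the set of minimal
states has only one extreme point. So it consists of a single ergodic state
$\om_0$. By uniqueness, $\om_0$ is invariant under rotations about the $z$-axis
and under spin reversal.

Let $B$ be a self-adjoint element of the commutant of $\A$ in the GNS
representation, and let $A=A^*\in\A$. The regular function
$\langle B\Om,t(u)A\Om\rangle$ is real on both boundary lines, so it is constant.
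Hence $t(u)B\Om=t(0)B\Om=t(0)^{-1}B\Om$ for all real $u$.

Let $B_k$ be the component of spin $k$ of $B-t(0)Bt(0)^{-1}$. It lies in the
commutant, and $t(u)B_k\Om=-B_k\Om$. As $\Om$ separates the commutant,
translation changes the sign of $B_k$. By (\ref{asy}), $t(u)\to1$ on $\Hs_0$ as
$u\to\infty$, so $B_0=0$. For $k\ne0$, the operators $B_k^*B_k$ and $B_k^2$ are
translation invariant, hence scalar by ergodicity. The second one has spin $2k$,
so it is zero. Then $(B_k^*B_k)B_k=0$, and $B_k=0$. Therefore $B$ is translation
invariant, and so it is a scalar.\qed

\section{Proof of Theorem \protect\ref{T1}}

It remains to show that every ground state equals $\om_0$. The idea is that a
ground state is stationary for all the conserved charges, and that this forces
translation invariance. Put $\varphi_L(j)=\min\{1,\max\{0,2-|j|/L\}\}$ and
$$
S_L^{(l)}=\sum_j\varphi_L(j)\,e_j^{(l)} .
$$

\begin{prop}\label{form}
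Let $\om$ be any ground state. In its GNS representation, for each $l$:

\noindent{\rm (i)} $|\langle\psi,\sum_{j\in I}e_j^{(l)}\psi\rangle|\le
C_l\langle\psi,(H_\om+1)\psi\rangle$ for all $I$ and all $\psi$ in the form
domain of $H_\om$, and the same bound holds for $S_L^{(l)}$;

\noindent{\rm (ii)} $[H,S_L^{(l)}]\to0$ weakly as $L\to\infty$.
\end{prop}

\proof
Let $v$ be a lowest unit eigenvector of $H_I$, and let $v_k$ be an orthonormal
basis of the finite tensor product on which $H_I$ acts. Put
$A_k=|v\rangle\langle v_k|$. Only two terms of $H$ cross the ends of the
interval. So (\ref{Emin}) gives
$$
0\le\sum_k\langle A_k\psi,H_\om A_k\psi\rangle
\le\langle\psi,H_\om\psi\rangle-\langle\psi,H_I\psi\rangle+4\|h_0\|\,\|\psi\|^2 .
$$
Together with Proposition \ref{ring}(i) this proves (i) for intervals. The
operator $S_L^{(l)}$ is an average of sums over intervals.

For a unit vector $\psi$ in the form domain, average the translates of its state
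over intervals of growing length. By (i) with $l=0$, every limit point is
minimal, and so equals $\om_0$. By polarization and density, the corresponding
averages of a local operator $J$ converge weakly to the scalar $\om_0(J)$.

On every long ring, $[Q_L^{(0)},Q_L^{(l)}]=0$. Expand $[H,e_0^{(l)}]$ in products
of Pauli matrices. The coefficients then sum to zero within each translation
class. Hence $[H,e_j^{(l)}]=J_j-J_{j+1}$, where the $J_j$ are the translates of a
local operator. So $[H,S_L^{(l)}]$ is the difference of two averages of $J_j$
over intervals of length $L$, and (ii) follows.\qed

\begin{prop}\label{stat}
Every ground state satisfies $\om\circ\al_u=\om\circ\al_0$ for all real $u$.
\end{prop}

\proof
We prove by induction on $l$ that, for all ground states and all local $A$,
\begin{equation}\label{ind}
\sum_j\om([e_j^{(l)},A])=0 .
\end{equation}
For $l=0$ this is the stationarity of ground states. Let $l\ge1$, and assume
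(\ref{ind}) for all smaller indices. The first formula in (\ref{Suth}) gives
$\om(\al_u(A))=\om(\al_0(A))+O(u^{l+1})$. The second one then shows that
$\om(e_j^{(l)})$ does not depend on $j$. Its sums over intervals are bounded by
Proposition \ref{form}(i), so $\om(e_j^{(l)})=0$.

Let $P_0$ be the projection onto $\ker H_\om$. The last conclusion holds for
every ground state, and in particular for all unit vectors of $\ker H_\om$. So
$P_0S_L^{(l)}P_0=0$. For $\psi$ in the domain of $H_\om^2$, Proposition
\ref{form}(ii) gives
$$
\langle\Om,S_L^{(l)}H_\om\psi\rangle=\langle[H,S_L^{(l)}]\Om,\psi\rangle\to0 .
$$
The vectors $H_\om\psi$, together with $\ker H_\om$, span a dense subspace of the
form domain in the form norm. By Proposition \ref{form}(i), the functionals
$\langle\Om,S_L^{(l)}\,\cdot\,\rangle$ are uniformly bounded in that norm. Hence
$\om(S_L^{(l)}A)\to0$ for every local $A$. Taking adjoints, we also get
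$\om(AS_L^{(l)})\to0$. This proves (\ref{ind}).

By (\ref{Suth}), all derivatives of the analytic function $\om(\al_u(A))$ vanish
at $u=0$.\qed

Let $\om$ be a ground state, and let $A$ be local of spin zero. By (\ref{asy}),
$\al_u(A)\to A$ as $u\to\infty$. So Proposition \ref{stat} gives
$\om(\al_0(A))=\om(A)$. The average of $\om$ over rotations about the $z$-axis is
therefore translation invariant. It is minimal by Proposition \ref{form}(i), so
it equals $\om_0$. Since $\om_0$ is pure, all the states in this average coincide
with it. Hence $\om=\om_0$. The statement on regular solutions is Corollary
\ref{sol} together with Proposition \ref{uniq}.\qed

\section{Proof of Theorems \protect\ref{T2} and \protect\ref{T3}}

We first prove Theorem \ref{T2}. By (\ref{iota}) and the exchange relation, the
image of $\iota_{\bu,\bu'}$ contains the images of $\iota_\bu$ and $\iota_{\bu'}$.
The inclusions depend only on differences of the parameters, and each
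$\iota_\bu$ is injective. So $\tau_s$ is a well defined isometric automorphism of
the union of these images. The union contains all local elements of $\A_+$, so
$\tau_s$ extends to $\A_+$, continuously in $s$.

We have $\tau_s(\si_j)=\al_s^{j-1}(\sR_0(s))$. By (\ref{Suth}), its derivative at
$s=0$ is $i[\si_j,(j-1)h_{j-1}+jh_j]=-i[K,\si_j]$. A common shift of all
arguments maps regular solutions to regular solutions. Hence
$\om\circ\tau_s=\om$ on $\A_+$, by Proposition \ref{uniq}.

Let $B=\iota_\bu(\si^{(1)}\otimes\dots\otimes\si^{(m)})$, where each factor is
the identity or a Pauli matrix. Consider the regular function
$$
\xi(s)=\pm\,t^{\si^{(1)}}(u_1+s)\cdots t^{\si^{(m)}}(u_m+s)\,\Om .
$$
It is continuous up to the boundary because the boundary values of $t^\si$ are
unitary. By (\ref{rot}) and (\ref{iota}), the sign can be chosen so that
$\xi(s+i)=\tau_s(B)\Om$ for real $s$. On the real line $\xi(s)=B_s^-\Om$, where
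$B_s^-\in\A_-$ is self-adjoint: up to sign, it is given by the mirror image of
the construction (\ref{iota}).

For $A\in\A_+$ put $f(s)=\langle A^*\Om,\xi(s)\rangle$ if $\Im s\ge0$, and
$f(s)=\langle\xi(\bar s),A\Om\rangle$ if $\Im s\le0$. The two definitions agree
on the real line, since $A$ commutes with $B_s^-$. So $f$ is analytic for
$|\Im s|<1$, and
$$
f(s+i)=\om(A\,\tau_s(B)),\qquad f(s-i)=\om(\tau_s(B)\,A).
$$
This is the KMS condition. A vector orthogonal to $\A_+\Om$ is orthogonal to all
$A\xi(s+i)$, and hence to $A\xi(0)$. For $\bu=0$ the operators $B_0^-$ span the
local elements of $\A_-$. So such a vector is zero, and Theorem \ref{T2} is
proved.\qed

Define a unitary group on $\Hs$ by $U_sA\Om=\tau_s(A)\Om$ for $A\in\A_+$. From
(\ref{iota}) we get $\tau_s\al_u=\al_{u+s}\tau_s$ on $\A_+$. Thus
\begin{equation}\label{boost}
U_s\,t(u)\,U_s^{-1}=t(u+s),\qquad \sR_0(u)\Om=U_u\si_1\Om .
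\end{equation}
In particular, $\|\partial_u\sR_x(u)\Om\|$ depends neither on $x$ nor on the real
number $u$. We now prove the four parts of Theorem \ref{T3}.

\medskip\noindent
(i) Let $A$ be local. The vector $t(u)A\Om$ is analytic in $\St$. It equals
$\al_u^{-1}(A)\Om$ near the real line, and $\al_{u-i}(A)\Om$ near the line
$\Im u=1$. So it is analytic for $-\delta<\Im u<1+\delta$. Apply this to a
countable total set of such vectors. An analytic function with values in a direct
integral has analytic components almost everywhere. Hence $\Lambda$ is analytic in
the same strip, and
$$
|\Lambda|\le1\ \hbox{ on }\St,\qquad|\Lambda|=1\ \hbox{ on }\mathbb R,\qquad
\Lambda(u)\Lambda(u+i)=1\ \hbox{ for }|\Im u|<\delta .
$$
It follows that the zeros lie in $\delta\le\Im u\le1-\delta$, and that
$\Lambda(\bar u+i)=\overline{\Lambda(u)}$. The function $\Lambda$ is inner, and its
singular factor can only come from the two ends of $\St$. Therefore
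$Q=-i\Lambda'/\Lambda$ is given on the real line by
\begin{equation}\label{Q}
Q(u)=\sum_j\frac{\pi\sin\pi y_j}{\ch\pi(u-\theta_j)-\cos\pi y_j}
+a_+e^{\pi u}+a_-e^{-\pi u},\qquad a_\pm\ge0 .
\end{equation}
We also regard $Q(u)$ as a multiplication operator. By (\ref{Suth}), $Q(0)$
agrees with $H_\om$ on a core, so $Q(0)=H_\om$. Further,
\begin{equation}\label{mean}
\langle A\Om,Q(u)A\Om\rangle=i\,\langle\al_u(A)\Om,\partial_u\al_u(A)\Om\rangle .
\end{equation}
This is bounded in $u$, by (\ref{asy}) and (\ref{boost}). Hence $a_\pm=0$, which
proves (i).

\medskip\noindent
(ii) The $j$-th term of (\ref{Q}) has integral $2\pi(1-y_j)$. By the symmetry of
the zeros, $\int Q(u)\,du=\pi N$, where $N$ is their number. Let $\sin k\ga=0$.
Then (\ref{asy}) and (\ref{boost}) show that (\ref{mean}) is $O(e^{-\ga|u|})$ for
$A$ of spin $k$. So $N$ has finite mean in a dense set of vectors of $\Hs_k$, and
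is finite there. Also, $t(u)\to\cos k\ga$ on $\Hs_k$ at both ends of the real
line. Hence $\pi N\in2\pi\mathbb Z$.

\medskip\noindent
(iii) Consider the bounded families of vectors $\zeta_x(u)\Om$, $\zeta_x'(u)\Om$
and $\zeta_x(u)\zeta_x'(u)\Om$. By the remark after (\ref{asy}), replacing $x$ by
$x-1$ changes them by $O(e^{-\ga|u|})$. Their weak limit points as
$u\to\pm\infty$ are thus translation invariant, and hence multiples of $\Om$.
Their components along $\Om$ do not depend on $u$, by (\ref{boost}). The first
two components vanish by spin reversal. Since $\zeta_0'(0)=i[\si_1^z,h_1]$, the
third equals $-i\eta$, where
$$
\eta=\om(\si_1^zh_1\si_1^z-h_1)=-\frac{2\ga}{\sin\ga}\,\om(\si_1^x\si_2^x).
$$
The ground state is unique and pure, so $\ker H_\om=\mathbb C\Om$. The vector
$\si_1^z\Om$ is orthogonal to $\Om$ and has energy $2\eta$. Hence $\eta>0$.

Now (\ref{asy}) shows that $t(u)\to\cos k\ga$ weakly on $\Hs_k$ as
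$u\to\pm\infty$. Suppose that, on a set of positive spectral measure, only
finitely many $\theta_j$ are positive. On that set $Q$ is integrable at
$+\infty$, so $\Lambda(u)$ has a limit of modulus one. This contradicts
$|\cos k\ga|<1$. The negative $\theta_j$ are treated in the same way.

For a unit vector $A\Om$ with $A$ local of spin $k$, formulas (\ref{asy}) and
(\ref{mean}) and the weak limits just found give
$$
\lim_{u\to\pm\infty}\langle A\Om,Q(u)A\Om\rangle=\eta\sin^2k\ga .
$$
The terms of (\ref{Q}) have uniformly exponential tails, and are bounded below
for $|u-\theta_j|\le1$. As (\ref{mean}) is bounded, so is the mean number of
$\theta_j$ in a unit interval. The mean number in $[0,\ell]$ therefore equals
$\pi^{-1}\int_0^\ell\langle A\Om,Q(u)A\Om\rangle\,du+O(1)$, and similarly for
$[-\ell,0]$. This proves (iii).

\medskip\noindent
(iv) On $\Om^\perp$ we have $Q(0)>0$. The real analytic function $Q$ is not
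constant there, since otherwise $\Lambda(u)\Lambda(u+i)$ would not be constant.
Let $\mathcal N\subset\mathbb R$ be a Borel set of Lebesgue measure zero. Then
$\{s:Q(s)\in\mathcal N\}$ has measure zero. For $\psi\perp\Om$, formula
(\ref{boost}) and Fubini's theorem give
$$
\int\|1_{\mathcal N}(H_\om)U_s^{-1}\psi\|^2\,ds
=\int\|1_{\mathcal N}(Q(s))\psi\|^2\,ds=0 .
$$
The first integrand is continuous, so $1_{\mathcal N}(H_\om)\psi=0$. This proves
absolute continuity.

By (\ref{boost}), the values $Q(s)$ lie in the spectrum of $H_\om$ for all
rational $s$, and hence for all real $s$. On $\Hs_0$ we have $Q(s)\to0$ as
$s\to\infty$, by (ii). So the spectrum contains $[0,Q(0)]$. Finally, $Q(0)$ is
not essentially bounded on $\Hs_0$, because the vector
$\si_2^z\si_4^z\cdots\si_{2l}^z\Om$ has energy $2l\eta$.\qed

\section*{Appendix}

For $|\Im u|<1$ the scalar factor of the $R$-matrix is
$$
\kappa(u)=\exp\Bigl(i\int_0^\infty\frac{\sin ux}{x}\,
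\frac{\sh\frac{(\pi-\ga)x}{2\ga}}{\sh\frac{\pi x}{2\ga}\,\ch\frac x2}\,dx\Bigr).
$$
It satisfies $\kappa(u)^{-1}=\kappa(-u)=\overline{\kappa(\bar u)}$ and is bounded
for $|\Im u|\le1/2$. The classical integral
$$
\int_0^\infty\frac{\sin vx}{x}\,\frac{\sh\frac{(\pi-\ga)x}{2\ga}}{\sh\frac{\pi x}{2\ga}}\,dx
=\arctan\Bigl(\cot\frac\ga2\,\tanh\ga v\Bigr),
$$
used with $u=i/2-v$, gives $\kappa(i-u)=-b(u)\kappa(u)$. Since $b(i-u)=1/b(u)$
and $c(i-u)=-c(u)/b(u)$, we obtain $\bar R(i-u)=-\bar R(u)^\sharp$. This proves
(\ref{cross}). It also shows that $\bar R$, being bounded for
$0\le\Im u\le1/2$, is regular on $\St$.

\end{document}
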